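\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A short proof of exponential decay\\ for the two-dimensional Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that spin correlations in the $O(\NN)$ model on $\Z^2$ decay exponentially for every integer $\NN\geq3$ and every inverse temperature. This was predicted by Polyakov, and proved recently by OpenAI and by Ding, Huang and Yang. The new step is a square function bound: the conditional expectations of the spin current, given the boundaries of squares, are square summable over all positions and all scales. Its proof consists of two integrations by parts and the Cauchy--Schwarz inequality. The conditional currents must therefore be small at some scale. This forces the stiffness of a large annulus to be small, and classical correlation inequalities finish the argument.
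\end{abstract}

\section{Introduction}

The spin $O(\NN)$ model attaches a unit vector $\sigma_v\in\mathbb S^{\NN-1}$ to each vertex $v\in\Z^2$. For $\NN=3$ it is called the Heisenberg model. Let $E$ be the set of nearest-neighbor edges and fix $\beta>0$. We call couplings $K=(K_{uv})_{uv\in E}$ \emph{admissible} if they lie in $[0,\beta]$ and only finitely many are nonzero, and we put
\begin{equation}
  H(\sigma):=-\sum_{uv\in E}K_{uv}\,\sigma_u\cdot\sigma_v .
\end{equation}
Given $P\subset\Z^2$ and $\zeta\in\mathbb S^{\NN-1}$, we \emph{pin} $\sigma_v=\zeta$ for all $v\in P$ and define
\begin{equation}
  \av{F}^{P,\zeta}_K:=\frac1Z\int F(\sigma)e^{-H(\sigma)}d\sigma,\qquad Z:=\int e^{-H(\sigma)}d\sigma,
\end{equation}
where $d\sigma$ is the product of uniform probability measures over the vertices outside $P$. The choice $P=\varnothing$ is the free boundary condition. Distances on $\Z^2$ are measured in the $\ell^\infty$ norm, written $|\cdot|$.

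Our aim is a short proof of the following theorem, predicted by Polyakov~\cite{Pol75}.

\begin{theorem}\label{thm:main}
For every $\beta>0$ there is $c=c(\beta)>0$ such that, for every integer $\NN\geq3$, all admissible $K$, and all $P$, $\zeta$ and $u$,
\begin{equation}\label{eq:one-point}
  0\leq\av{\sigma_u\cdot\zeta}^{P,\zeta}_K\leq 2e^{-c\,\dist(u,P)} .
\end{equation}
Under the free boundary condition, for all $u,v\in\Z^2$,
\begin{equation}\label{eq:two-point}
  0\leq\av{\sigma_u\cdot\sigma_v}^{\varnothing}_K\leq 2e^{-c|u-v|}.
\end{equation}
\end{theorem}

\begin{remark}
By symmetry $\av{\sigma_u}^{P,\zeta}_K$ is a multiple of $\zeta$, so \eqref{eq:one-point} bounds all its coordinates. Taking $K=\beta$ on the edges that meet a box, and $P$ its outer boundary, gives the first assertion of \cite[Theorem~1.1]{DHY26}. Taking $K=\beta$ on the edges inside the box in \eqref{eq:two-point} gives the second. The weakened couplings allowed in the remark after that theorem are covered as well, and so is \cite[Theorem~1.1]{OAI26}.
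\end{remark}

\begin{remark}
Ding, Huang and Yang have a further theorem, on a loop model with non-integer $\NN>2$. Our argument needs three actual spin components and does not reprove it. We also do not treat non-constant boundary conditions. For large $\beta$ our constants give $1/c\leq\exp(C\beta^6\log\beta)$, whereas the proof in \cite{OAI26} works at the smaller scale $\exp(C\beta^2)$, as computed in \cite{Pei26}.
\end{remark}

The difficulty lies in showing that it costs almost nothing to reverse the spins on the inner boundary of a large annulus. For an integer $R\geq1$, let $Z^{\pm}_R$ be the partition function in which $\sigma_v=\pm\zeta$ for $|v|=R$ and $\sigma_v=\zeta$ for $|v|\geq4R$.

\begin{theorem}\label{thm:twist}
Let $\NN=3$, let $M\geq2$ be an integer, and let $R$ be a positive multiple of $M^{M^2}$. Then for all admissible $K$,
\begin{equation}
  1-\frac{Z^-_R}{Z^+_R}\leq 7200\,\beta\sqrt{\frac{1+\beta}{M}} .
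\end{equation}
\end{theorem}

\begin{remark}
The closest earlier work is \cite{OAI26}, whose Proposition~3.1 is a quantitatively stronger bound of this kind. There it comes from a fourth derivative of a twisted partition function. That derivative has fifteen terms, and it is summed over a family of Fourier modes designed to satisfy a Hilbert--Schmidt estimate. Exponential decay is then deduced from the sign-cluster representation of \cite{CC98}, FKG inequalities for amplitudes and bonds, and a sum over coarse paths. The proof in \cite{DHY26} uses loop soups, a Gaussian tail for the number of crossing loops, and a spin wave adapted to a random multiscale family of boxes. In the proof below only second derivatives of the partition function occur, the test functions are products of trapezoids, and there are no loops, clusters or coarse graining.
\end{remark}

We recall the background briefly. For $\NN\geq2$ the planar model has no spontaneous magnetization \cite{MW66,Mer67}, and its correlations are bounded by a negative power of the distance \cite{MS77}. For $\NN=2$ and large $\beta$ there is also a power-law lower bound \cite{FS81}, so Theorem~\ref{thm:main} is false in that case. For $\NN\geq3$, exponential decay was known before 2026 at high temperature (see \cite{AS80}) and for $\NN$ large in terms of $\beta$ \cite{Kup80}. The obstacles to viewing the Heisenberg model as an XY model in a random environment are examined in \cite{AGS25}. Isotropy matters: any fixed easy-plane anisotropy restores power-law decay at low temperature \cite{GdM26}, although at fixed $\beta$ exponential decay survives a small enough anisotropy \cite{Pei26}. The method of \cite{OAI26} has also been adapted to the $\mathbb{RP}^2$ model \cite{Osh26}.

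We now describe the proof of Theorem~\ref{thm:twist}. The cost of the reversal is bounded by the stiffness of the annulus, that is, the second-order response to a twist about the $\xx$-axis. The usual spin wave shows that the stiffness is $O(\beta)$. To improve on this, tile the annulus by squares $Q$ of one size, and let $m_Q$ be the conditional expectation of the $\xx$-current through the bulk of $Q$ given the spins on $\partial Q$. The stiffness is small if $\sum_Q\av{m_Q^2}$ is small for \emph{one} size of squares (Lemma~\ref{lem:localize}). This part would be equally valid for the XY model.

The third component enters as follows. A rotation about the $\zz$-axis inside $Q$ turns the $\yy$-current into the $\xx$-current. Up to an explicit error, $m_Q$ is therefore the conditional covariance of a single random variable, the total $\yy$-current, with the change of energy under this rotation. For nested squares these energy changes behave like the increments in a stochastic integral. A Bessel-type inequality then bounds the sum of $\av{m_Q^2}$ over \emph{all} sizes by a constant that does not depend on the number of sizes (Theorem~\ref{thm:square}). Some size must contribute very little.

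\paragraph{Statement on sources.}
No result of \cite{OAI26} or \cite{DHY26} is used as an input, but several ideas come from them. Both compare equal and opposite boundary values on an annulus, uniformly in the couplings, and both accumulate a gain over many scales. The use of a commutator of rotations to control the stiffness, and the passage from $\NN=3$ to larger $\NN$ by conditioning, appear in \cite{OAI26}. Sections~\ref{sec:prelim} and~\ref{sec:ineq} contain classical material, with proofs. The bumps of Section~\ref{sec:square} resemble the hierarchical bases of finite element theory \cite{Yse86}, and Lemma~\ref{lem:localize} is in the spirit of subadditivity in homogenization \cite{DM86}. To our knowledge, what is new is Theorem~\ref{thm:square} and the deduction of Theorem~\ref{thm:twist} from it.

\section{Preliminaries}\label{sec:prelim}

Until the last step of the proof of Theorem~\ref{thm:main} we take $\NN=3$. The coordinate axes are $e_\xx,e_\yy,e_\zz$, the pinned value is $\zeta=e_\zz$, and we omit $\zeta$, $K$ and $P$ from the notation when possible. Observables depend on finitely many spins, so all integrals are finite-dimensional.

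\subsection{Notation and two standard facts}

Orient each edge $uv$ so that $v$ is to the right of or above $u$. A \emph{form} is a finitely supported function $a:E\to\mathbb R$, and $\|a\|^2:=\sum_{uv}a_{uv}^2$. For a finitely supported $g:\Z^2\to\mathbb R$ we define the forms
\[
  (\nabla g)_{uv}:=g_v-g_u,\qquad (ga)_{uv}:=g_u\,a_{uv}.
\]

Rotation invariance of the free measure gives, for every $\NN\geq2$,
\begin{equation}\label{eq:free-pinned}
  \av{\sigma_u\cdot\sigma_v}^{\varnothing}_K=\av{\sigma_u\cdot\zeta}^{\{v\},\zeta}_K .
\end{equation}
We also use the first Griffiths inequality: every monomial in the coordinates of the spins has nonnegative expectation. To see this, expand $e^{-H}$ in a power series and note that all moments of the uniform measure on the sphere are nonnegative, as are the coordinates of $e_\zz$.

\subsection{Currents and Ward identities}

For $\ii,\jj\in\{\xx,\yy,\zz\}$ and forms $a,b$, define the \emph{current} $J^\ii$ and the \emph{contact term} $S^{\ii\jj}$ by
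\begin{align*}
  J^\ii(a)&:=\sum_{uv}K_{uv}\,a_{uv}\;e_\ii\cdot(\sigma_u\times\sigma_v),\\
  S^{\ii\jj}(a,b)&:=\sum_{uv}K_{uv}\,a_{uv}b_{uv}\;(e_\jj\times\sigma_u)\cdot(e_\ii\times\sigma_v).
\end{align*}
The contact term is symmetric in $a$ and $b$, and for every configuration
\begin{equation}\label{eq:S-bound}
  |S^{\ii\jj}(a,b)|\leq\beta\|a\|\,\|b\| .
\end{equation}
Let $O^\ii_t$ be the rotation by angle $t$ about $e_\ii$. For $g:\Z^2\to\mathbb R$ put
\[
  D^\ii_gF(\sigma):=\frac{d}{dt}\Big|_{t=0}F\big((O^\ii_{tg_v}\sigma_v)_{v}\big).
\]
Identities of the following type go back to \cite{DLP79,AS80}.

\begin{lemma}\label{lem:ward}
Let $g$ be finitely supported and vanish on $P$. For every smooth $F$ and every form $a$,
\begin{align}
  \av{F\,J^\ii(\nabla g)}&=\av{D^\ii_gF},\label{eq:ibp}\\
  D^\ii_gJ^\ii(a)&=S^{\ii\ii}(\nabla g,a),\label{eq:same-axis}\\
  D^\zz_gJ^\yy(a)&=J^\xx(ga)+S^{\zz\yy}(\nabla g,a).\label{eq:commutator}
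\end{align}
\end{lemma}

\begin{proof}
On an edge $uv$, view the motion as a common rotation of both spins at speed $g_u$, together with a rotation of $\sigma_v$ alone at speed $(\nabla g)_{uv}$. The common rotation preserves $\sigma_u\cdot\sigma_v$ and rotates the vector $w=\sigma_u\times\sigma_v$. The second rotation moves $\sigma_v$ with velocity $(\nabla g)_{uv}\,e_\ii\times\sigma_v$.

It follows that $D^\ii_gH=J^\ii(\nabla g)$. Since rotations preserve $d\sigma$, we have $\int D^\ii_g(Fe^{-H})\,d\sigma=0$, which is \eqref{eq:ibp}.

Next, $e_\jj\cdot w=(e_\jj\times\sigma_u)\cdot\sigma_v$, so the second rotation contributes $S^{\ii\jj}(\nabla g,a)$ to $D^\ii_gJ^\jj(a)$. The common rotation changes $e_\jj\cdot w$ at rate $g_u\,e_\jj\cdot(e_\ii\times w)$. This is $0$ if $\ii=\jj$, and $g_u\,e_\xx\cdot w$ if $(\ii,\jj)=(\zz,\yy)$.
\end{proof}

\subsection{The stiffness}

The \emph{stiffness}, or helicity modulus \cite{FBJ73}, about the axis $\ii$ is the symmetric bilinear form
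\[
  \Pi^\ii(a,b):=\av{S^{\ii\ii}(a,b)}-\av{J^\ii(a)J^\ii(b)} .
\]
By \eqref{eq:ibp} and \eqref{eq:same-axis},
\begin{equation}\label{eq:gauge}
  \Pi^\ii(a,\nabla g)=0\qquad\text{whenever $g$ is finitely supported and vanishes on $P$.}
\end{equation}
Define the twisted partition function
\[
  Z^\ii(a):=\int\exp\Big(\sum_{uv}K_{uv}\,\sigma_u\cdot O^\ii_{a_{uv}}\sigma_v\Big)d\sigma .
\]
Replace $a$ by $ta$. At $t=0$ the first two derivatives of the exponent are $-J^\ii(a)$ and $-S^{\ii\ii}(a,a)$. Hence
\begin{equation}\label{eq:second-derivative}
  \Pi^\ii(a,a)=-\frac1Z\frac{d^2}{dt^2}\Big|_{t=0}Z^\ii(ta).
\end{equation}

\begin{lemma}\label{lem:fourier}
For $\ii\in\{\xx,\yy\}$ and every form $a$,
\begin{equation}\label{eq:twist-by-stiffness}
  0\leq1-\frac{Z^\ii(a)}{Z}\leq\frac12\,\Pi^\ii(a,a),
\end{equation}
and
\begin{equation}\label{eq:J-bound}
  \av{J^\ii(a)^2}\leq\beta\|a\|^2 .
\end{equation}
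\end{lemma}

\begin{proof}
Use cylindrical coordinates $(\sigma^\ii_v,r_v,\theta_v)$ about $e_\ii$, with the angle measured from $e_\zz$. Then $\theta_v=0$ on $P$, and
\[
  \sigma_u\cdot O^\ii_{a_{uv}}\sigma_v=\sigma^\ii_u\sigma^\ii_v+r_ur_v\cos(\theta_v-\theta_u+a_{uv}).
\]
On each edge insert the Fourier series $e^{\kappa\cos t}=\sum_{n\in\Z}I_n(\kappa)e^{int}$. Its coefficients are nonnegative and decay faster than exponentially, uniformly in $\kappa\in[0,\beta]$. Every integral over an unpinned angle equals $0$ or $1$. After integrating over the $\sigma_v^\ii$ and taking real parts, we obtain
\[
  \frac{Z^\ii(a)}{Z}=\sum_np(n)\cos(n\cdot a),
\]
where $p$ is a probability distribution on integer-valued forms which has finite second moments and does not depend on $a$. By \eqref{eq:second-derivative}, $\Pi^\ii(a,a)=\sum_np(n)(n\cdot a)^2$. Now \eqref{eq:twist-by-stiffness} follows from $0\leq1-\cos t\leq t^2/2$. In particular $\Pi^\ii(a,a)\geq0$, and this together with \eqref{eq:S-bound} gives \eqref{eq:J-bound}.
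\end{proof}

\section{Correlation inequalities for the Heisenberg model}\label{sec:ineq}

This section provides the two recursions that turn Theorem~\ref{thm:twist} into exponential decay. Both rest on inequalities of Dunlop \cite{Dun76} and of Kunz, Pfister and Vuillermot \cite{KPV76}, which we prove by Ginibre's duplication method \cite{Gin70}.

\subsection{Monotonicity under pinning}

A \emph{$\zz$-polynomial} is a polynomial in the variables $\sigma^\zz_v$ with nonnegative coefficients. For a $\zz$-polynomial $U$, let $\av{\cdot}_U$ be the expectation obtained by replacing $e^{-H}$ with $e^{-H+U}$.

\begin{lemma}\label{lem:dunlop}
For all $\zz$-polynomials $U,F,G$ and all vertices $u,v$,
\[
  \av{FG}_U\geq\av{F}_U\av{G}_U,\qquad
  \av{F\sigma^\xx_u\sigma^\xx_v}_U\leq\av{F}_U\av{\sigma^\xx_u\sigma^\xx_v}_U .
\]
\end{lemma}

\begin{proof}
Interactions with pinned spins can be absorbed in $U$, so assume that no spin is pinned. Write $\sigma_v=(r_v\cos\theta_v,r_v\sin\theta_v,s_v)$ with $r_v=\sqrt{1-s_v^2}$, and put $W_{uv}:=r_ur_v\cos(\theta_u-\theta_v)$. By invariance under rotations about $e_\zz$, we may replace $\sigma^\xx_u\sigma^\xx_v$ by $\frac12W_{uv}$.

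Mark a second copy of the system with primes. Let $\mathcal C$ be the set of polynomials with nonnegative coefficients in the quantities
\[
  s_v\pm s'_v,\qquad r'_v\pm r_v,\qquad\cos(\theta'_u-\theta'_v)\pm\cos(\theta_u-\theta_v).
\]
We claim that each monomial in these quantities has a nonnegative integral against $d\sigma\,d\sigma'$. The integral factorizes into an angular part and one radial part for each site.

For the angular part, write $\theta=\alpha+\gamma$ and $\theta'=\alpha-\gamma$ with independent uniform angles $\alpha_v,\gamma_v$. The two angular quantities become $2\cos(\alpha_u-\alpha_v)\cos(\gamma_u-\gamma_v)$ and $2\sin(\alpha_u-\alpha_v)\sin(\gamma_u-\gamma_v)$. Any product of them has the form $\psi(\alpha)\psi(\gamma)$, so its integral is a square.

A radial part is the integral of $(s+s')^i(s-s')^j(r'-r)^k(r'+r)^l$. The symmetries $(s,s')\mapsto(-s,-s')$ and $(s,s')\mapsto(s',s)$ show that it vanishes unless $i,j,k$ have the same parity. In that case the integrand is nonnegative, because $(s+s')(s-s')(r'-r)=(r'+r)(r'-r)^2$. This proves the claim.

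Repeated use of
\[
  2(AB\pm A'B')=(A+A')(B\pm B')+(A-A')(B\mp B')
\]
shows that $\mathcal C$ contains $F\pm F'$ for every $\zz$-polynomial $F$, and also $W'_{uv}\pm W_{uv}$. In particular it contains the exponent $(-H+U)+(-H'+U')$ of the doubled system. Expanding the exponential, we see that $(F-F')(G-G')$ and $(F-F')(W'_{uv}-W_{uv})$ have nonnegative expectations. These are the two inequalities.
\end{proof}

\begin{corollary}\label{cor:monotone}
For every $\zz$-polynomial $U$, the quantity $\av{\sigma^\zz_u}_{\lambda U}$ is nondecreasing in $\lambda\geq0$. Moreover, $\av{\sigma^\zz_u}^P$ is nondecreasing in $P$, and $\av{\sigma^\xx_u\sigma^\xx_v}^P$ is nonincreasing in $P$.
\end{corollary}

\begin{proof}
A derivative in $\lambda$ is a covariance with $U$, whose sign is given by Lemma~\ref{lem:dunlop}. Pinning a further vertex $w$ amounts to taking $U=\sigma^\zz_w$ and $\lambda\to\infty$, and only finitely many vertices matter.
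\end{proof}

\subsection{Two recursions}

Let $o$ be the origin and define
\[
  h(R):=\sup_K\av{\sigma^\zz_o}^{\{v:|v|\geq R\}}_K,\qquad
  \varepsilon(R):=\sup_K\Big(1-\frac{Z^-_R}{Z^+_R}\Big),
\]
where the suprema are over admissible couplings. Both numbers lie in $[0,1]$.

\begin{lemma}\label{lem:ring}
For every $R\geq1$, we have $h(4R)\leq\varepsilon(R)\,h(R)$.
\end{lemma}

\begin{proof}
Take $P=\{v:|v|\geq4R\}$ and $U=(\sum_{|v|=R}\sigma^\zz_v)^2$. As $\lambda\to\infty$ in $\av{\cdot}_{\lambda U}$, the spins on $\{|v|=R\}$ become all equal to $e_\zz$ or all equal to $-e_\zz$, with probabilities proportional to $Z^+_R$ and $Z^-_R$. Given this sign, the mean of $\sigma^\zz_o$ is $\pm\av{\sigma^\zz_o}^{\{|v|\geq R\}}$. Corollary~\ref{cor:monotone} therefore gives
\[
  \av{\sigma^\zz_o}^P\leq\frac{Z^+_R-Z^-_R}{Z^+_R+Z^-_R}\,\av{\sigma^\zz_o}^{\{|v|\geq R\}}\leq\varepsilon(R)\,h(R).\qedhere
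\]
\end{proof}

The second recursion is a version of the inequality of Aizenman and Simon \cite{AS80}.

\begin{lemma}\label{lem:simon}
If $r\geq1$ is an integer and $\dist(u,P)>r$, then
\[
  \av{\sigma^\zz_u}^P\leq4\beta r\,h(r)\max_{|w-u|=r+1}\av{\sigma^\zz_w}^P .
\]
\end{lemma}

\begin{proof}
Let $B:=\{v:|v-u|\leq r\}$, and apply \eqref{eq:ibp} with $\ii=\yy$, $g=\mathbf 1_B$ and $F=\sigma^\xx_u$. Since $D^\yy_g\sigma^\xx_u=\sigma^\zz_u$, we get
\[
  \av{\sigma^\zz_u}^P=\sum_{v\in B,\ w\notin B,\ v\sim w}K_{vw}\Big(\av{\sigma^\xx_u\sigma^\xx_v\sigma^\zz_w}^P-\av{\sigma^\xx_u\sigma^\zz_v\sigma^\xx_w}^P\Big).
\]
The subtracted term is nonnegative by the first Griffiths inequality. The first term is at most $\av{\sigma^\xx_u\sigma^\xx_v}^P\av{\sigma^\zz_w}^P$ by Lemma~\ref{lem:dunlop}. As $|u-v|=r$, two uses of Corollary~\ref{cor:monotone}, together with \eqref{eq:free-pinned}, give
\[
  \av{\sigma^\xx_u\sigma^\xx_v}^P\leq\av{\sigma^\xx_u\sigma^\xx_v}^\varnothing=\tfrac13\av{\sigma^\zz_u}^{\{v\}}\leq\tfrac13h(r).
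\]
Finally, the sum has $4(2r+1)\leq12r$ terms.
\end{proof}

\section{A square function bound for conditional currents}\label{sec:square}

Fix an integer $M\geq2$. A \emph{square of level $k\geq1$} is a set $Q=w+\{0,\dots,\ell\}^2$ with $\ell=M^k$ and $w\in\ell\Z^2$. Its interior is $Q^\circ:=w+\{1,\dots,\ell-1\}^2$, and $\partial Q:=Q\setminus Q^\circ$. We attach to $Q$ the bump
\[
  g_Q\big(w+(s,t)\big):=\tau(s/\ell)\,\tau(t/\ell),\qquad\tau(s):=\max\big\{0,\min\{1,\,Ms,\,M(1-s)\}\big\}.
\]
It vanishes off $Q^\circ$, and on $Q$ it equals $1$ outside a boundary layer of width $\ell/M$.

For a smooth function $F$ of the spins in $Q$, write $\av{F\mid\partial Q}$ for its conditional expectation given all spins outside $Q^\circ$. Since the interaction is between nearest neighbors, this is a smooth function of the spins on $\partial Q$ alone. Given a form $a$, define the \emph{conditional current}
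\begin{equation}\label{eq:def-m}
  m_Q:=\av{J^\xx(g_Qa)\mid\partial Q}.
\end{equation}

\begin{theorem}\label{thm:square}
Let $\cQ$ be a finite set of squares, of arbitrary levels, that are disjoint from $P$. Then for every form $a$,
\[
  \sum_{Q\in\cQ}\av{m_Q^2}\leq16M\beta^2\|a\|^2 .
\]
\end{theorem}

We need one fact about the bumps. It is here that dimension two is essential: their energy is bounded independently of their size.

\begin{lemma}\label{lem:bumps}
The forms $\nabla g_Q$ are pairwise orthogonal, and $\|\nabla g_Q\|^2\leq4M$.
\end{lemma}

\begin{proof}
Along each of the $\ell-1$ interior rows of $Q$, the bump changes on $2\ell/M$ edges, by at most $M/\ell$ each time. So the rows contribute at most $2M$ to $\|\nabla g_Q\|^2$, and so do the columns.

Let $Q'\neq Q$ have level at most that of $Q$. If the levels are equal, then $g_Q=0$ on $Q'$. Otherwise the side of $Q'$ divides $\ell/M$, so on $Q'$ the function $g_Q$ is a product of an affine function of each coordinate. In both cases $g_Q$ is discrete harmonic at every interior vertex of $Q'$. Since $g_{Q'}$ vanishes at all other vertices, summation by parts gives $\nabla g_Q\cdot\nabla g_{Q'}=0$.
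\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Put
\[
  \Sigma:=\sum_{Q\in\cQ}\av{m_Q^2},\qquad G:=\sum_{Q\in\cQ}m_Q\,g_Q,\qquad T:=J^\zz(\nabla G)=\sum_{Q\in\cQ}m_Q\,J^\zz(\nabla g_Q).
\]
Thus $G$ is a random function on $\Z^2$. By Lemma~\ref{lem:bumps},
\begin{equation}\label{eq:G-energy}
  \av{\|\nabla G\|^2}\leq4M\Sigma .
\end{equation}
If the level of $Q'$ is at most that of $Q$, then $\partial Q$ does not meet the interior of $Q'$. Hence
\begin{equation}\label{eq:adapted}
  D^\zz_{g_{Q'}}m_Q=D^\zz_{g_{Q'}}m_{Q'}=0 .
\end{equation}

We first compute $\av{T^2}$. For each pair of squares $Q,Q'$, equal or not, apply \eqref{eq:ibp} with the bump of the smaller one. By \eqref{eq:adapted} and \eqref{eq:same-axis},
\[
  \av{m_Qm_{Q'}J^\zz(\nabla g_Q)J^\zz(\nabla g_{Q'})}=\av{m_Qm_{Q'}S^{\zz\zz}(\nabla g_Q,\nabla g_{Q'})}.
\]
Summing over all pairs and using \eqref{eq:S-bound} and \eqref{eq:G-energy}, we obtain an analogue of It\^o's isometry:
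\begin{equation}\label{eq:ito}
  \av{T^2}=\av{S^{\zz\zz}(\nabla G,\nabla G)}\leq4M\beta\Sigma .
\end{equation}

Next we pair $T$ with $J^\yy(a)$. By \eqref{eq:ibp}, \eqref{eq:adapted} and \eqref{eq:commutator},
\[
  \av{m_QJ^\zz(\nabla g_Q)J^\yy(a)}=\av{m_QJ^\xx(g_Qa)}+\av{m_QS^{\zz\yy}(\nabla g_Q,a)}.
\]
The first term on the right equals $\av{m_Q^2}$, by \eqref{eq:def-m}. Summing over $Q$ gives
\[
  \Sigma=\av{T\,J^\yy(a)}-\av{S^{\zz\yy}(\nabla G,a)}.
\]
By the Cauchy--Schwarz inequality, each term on the right has absolute value at most $\beta\|a\|\sqrt{4M\Sigma}$. For the first we use \eqref{eq:ito} and \eqref{eq:J-bound}, and for the second \eqref{eq:S-bound} and \eqref{eq:G-energy}. Thus $\Sigma\leq4\beta\|a\|\sqrt{M\Sigma}$, which is the claim.
\end{proof}

\section{From small conditional currents to exponential decay}

We first check that Theorem~\ref{thm:twist} suffices.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:twist}]
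Let $\NN=3$. By Theorem~\ref{thm:twist} there is $R_0=R_0(\beta)$ such that $\varepsilon(R)\leq1/8$ for all positive multiples $R$ of $R_0$. Lemma~\ref{lem:ring} gives $h(4^jR_0)\leq8^{-j}$ for all $j\geq0$. Fix $j$ with $2^j\geq8\beta R_0$ and put $r:=4^jR_0$, so that $4\beta r\,h(r)\leq1/2$. Iterating Lemma~\ref{lem:simon} yields
\[
  0\leq\av{\sigma^\zz_u}^P_K\leq2^{-\lfloor\dist(u,P)/(r+1)\rfloor}
\]
for all admissible $K$. This is \eqref{eq:one-point} with $c=(\log2)/(r+1)$.

Let $\NN\geq4$. After a rotation, $\zeta$ is the third basis vector. Write the first three coordinates of $\sigma_v$ as $\rho_v\omega_v$, with $\rho_v\in[0,1]$ and $\omega_v\in\mathbb S^2$. Condition on the other $\NN-3$ coordinates of all spins, which determines $\rho$. Then $\omega$ is a Heisenberg model pinned to $e_\zz$ on $P$, with the admissible couplings $K_{uv}\rho_u\rho_v$. The conditional mean of $\sigma_u\cdot\zeta=\rho_u\omega_u^\zz$ therefore satisfies \eqref{eq:one-point}, and so does its average.

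Finally, \eqref{eq:two-point} follows from \eqref{eq:one-point} and \eqref{eq:free-pinned}.
\end{proof}

It remains to prove Theorem~\ref{thm:twist}. From now on $R$ is a multiple of $M^{M^2}$, and
\[
  P:=\{v:|v|=R\text{ or }|v|\geq4R\},\qquad f_v:=\max\big\{0,\min\{1,\,3-|v|/R\}\big\},\qquad a:=\nabla f .
\]
The form $a$ equals $\pm1/R$ on $20R^2$ edges, all contained in $A:=\{v:2R\leq|v|\leq3R\}$, and it vanishes elsewhere. So $\|a\|^2=20$. For $1\leq k\leq M^2$, let $\cQ_k$ be the set of squares of level $k$ contained in $A$. Their side $\ell=M^k$ divides $R$, so they tile $A$ and there are $20R^2/\ell^2$ of them.

\subsection{Localizing the stiffness}

Since $f$ does not vanish on $P$, the identity \eqref{eq:gauge} does not apply to $a$. On each square, however, $a$ agrees with a gradient to which it does apply.

\begin{lemma}\label{lem:localize}
For every $1\leq k\leq M^2$,
\[
  \Pi^\xx(a,a)^2\leq6480\,\beta\Big(\sum_{Q\in\cQ_k}\av{m_Q^2}+\frac{160\beta}{M}\Big).
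\]
\end{lemma}

\begin{proof}
We omit the superscript $\xx$, and all sums are over $Q\in\cQ_k$. Assign each edge on which $a\neq0$ to one square of $\cQ_k$ containing it, and let $a_Q$ be the part of $a$ assigned to $Q$. Put $X_Q:=\av{J(a_Q)\mid\partial Q}$. This is also the conditional expectation of $J(a_Q)$ given the spins on the boundaries of all squares in $\cQ_k$. Hence $X:=\sum_QX_Q$ is a conditional expectation of $J(a)$, and
\begin{equation}\label{eq:projection}
  \av{X\,J(a)}=\av{X^2}\geq0 .
\end{equation}

Choose a corner $w$ of $Q$ and define
\[
  \phi_Q(v):=(f_v-f_w)\max\big\{0,\,1-\dist(v,Q)/\ell\big\}.
\]
This function vanishes on $P$, because $\dist(Q,P)\geq R\geq\ell$. Its gradient is supported on at most $18\ell^2$ edges. On these edges $|f_v-f_w|\leq2\ell/R$, and so $|\nabla\phi_Q|\leq3/R$. Therefore
\begin{equation}\label{eq:phi-energy}
  \sum_Q\|\nabla\phi_Q\|^2\leq20\cdot18\cdot9=3240 .
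\end{equation}
The form $b_Q:=a-\nabla\phi_Q$ vanishes on every edge contained in $Q$. Thus $S^{\xx\xx}(a_Q,b_Q)=0$, and $J(b_Q)$ does not depend on the spins in $Q^\circ$. By \eqref{eq:gauge},
\[
  \Pi(a_Q,a)=\Pi(a_Q,b_Q)=-\av{X_QJ(b_Q)}=\av{X_QJ(\nabla\phi_Q)}-\av{X_QJ(a)} .
\]
Sum over $Q$ and use \eqref{eq:projection}, followed by the Cauchy--Schwarz inequality, \eqref{eq:J-bound} and \eqref{eq:phi-energy}. This gives
\begin{equation}\label{eq:Pi-by-X}
  0\leq\Pi(a,a)\leq\sum_Q\av{X_QJ(\nabla\phi_Q)}\leq\Big(3240\,\beta\sum_Q\av{X_Q^2}\Big)^{1/2}.
\end{equation}

It remains to replace $X_Q$ by $m_Q$. An edge that starts in $Q^\circ$ lies in no other square of $\cQ_k$, so $g_Qa=g_Qa_Q$. The number of vertices of $Q$ at which $g_Q\neq1$ is
\[
  (\ell+1)^2-(\ell+1-2\ell/M)^2\leq4\ell^2/M,
\]
and two edges start at each of them. By Jensen's inequality and \eqref{eq:J-bound},
\[
  \sum_Q\av{(X_Q-m_Q)^2}\leq\beta\sum_Q\|a_Q-g_Qa_Q\|^2\leq\beta\cdot\frac{20R^2}{\ell^2}\cdot\frac{8\ell^2}{MR^2}=\frac{160\beta}{M}.
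\]
Inserting $X_Q^2\leq2m_Q^2+2(X_Q-m_Q)^2$ in \eqref{eq:Pi-by-X} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twist}}

Apply Theorem~\ref{thm:square} to the union of the $M^2$ families $\cQ_k$. Since $\|a\|^2=20$, at least one level $k$ satisfies
\[
  \sum_{Q\in\cQ_k}\av{m_Q^2}\leq\frac{320M\beta^2}{M^2}=\frac{320\beta^2}{M}.
\]
Lemma~\ref{lem:localize} at this level gives $\Pi^\xx(a,a)\leq1440\,\beta\sqrt{(1+\beta)/M}$.

For our choice of $P$ we have $Z=Z^+_R$. The substitution $\sigma'_v=O^\xx_{\pi f_v}\sigma_v$ preserves the uniform measures, sends the spins on $\{|v|=R\}$ to $-e_\zz$, and fixes those on $\{|v|\geq4R\}$. It also satisfies $\sigma'_u\cdot\sigma'_v=\sigma_u\cdot O^\xx_{\pi a_{uv}}\sigma_v$. Hence $Z^\xx(\pi a)=Z^-_R$, and \eqref{eq:twist-by-stiffness} yields
\[
  1-\frac{Z^-_R}{Z^+_R}\leq\frac{\pi^2}{2}\,\Pi^\xx(a,a)\leq7200\,\beta\sqrt{\frac{1+\beta}{M}} .
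\]
This proves Theorem~\ref{thm:twist}, and with it Theorem~\ref{thm:main}.\qed

\end{document}
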